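\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{algorithm}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opv}{{\rm opt}}
\newcommand{\cost}{{\rm cost}}
\newcommand{\prob}{P||\E\sum w_jC_j}
\newcommand{\hQ}{\widehat Q}
\newcommand{\hV}{\widehat V}
\newcommand{\hF}{\widehat F}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}

\title{Stochastic Scheduling on Identical Machines:\\
A Polylogarithmic Approximation for Arbitrary Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-preemptive scheduling of $n$ weighted jobs on $m$ identical machines. The processing times are independent random variables with known distributions, and their values are learned only by running the jobs. The goal is to minimize the expected weighted sum of completion times, and the benchmark is the best adaptive policy. For general distributions, earlier approximation ratios grow with the variability of the processing times or are at least linear in $m$, even for unit weights.

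We remove both dependencies. We give a deterministic polynomial-time policy that is an $\mathcal O(\log^8 n)$-approximation for arbitrary distributions, arbitrary weights and any number of machines. The method adapts an idea of B\'erczi, Kir\'aly and Omlor from scheduling with a non-renewable resource: choose a light set of jobs to postpone for each time scale, and postpone the union. In our setting the resource consists of the machines that are not blocked by long jobs, and its amount is random.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A scheduler often has to commit a job to a machine before knowing how long it will take. In stochastic scheduling, the distribution of each processing time is given. A solution is a policy, which decides what to start on the basis of what it has observed so far. The difficult instances contain jobs that are usually short but occasionally very long. Such jobs should be started early, yet each of them may block a machine, and too many of them may block all machines.

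In the three-field notation of \cite{GLLR}, our problem is $\prob$. It has been open whether this problem admits a polylogarithmic approximation with no assumption on the distributions or on the number of machines. We show that it does.

\paragraph{Previous work}
On a single machine it is optimal to order the jobs by weight over expected processing time \cite{Rothkopf}. For deterministic jobs on identical machines there is a PTAS \cite{SW}. M\"ohring, Schulz and Uetz \cite{MSU} gave a $\bigl(1+\frac{(m-1)(\nu+1)}{2m}\bigr)$-approximation for $\prob$, where $\nu$ bounds the squared coefficients of variation. Later work improved the constants \cite{JS} and covered unrelated machines \cite{SSU}, with ratios that are still linear in $\nu$. Eberle, Fischer, Matuschke and Megow \cite{EFMM} showed that every index policy loses a factor polynomial in $\nu$.

The best distribution-free guarantee known to us is due to Im, Moseley and Pruhs \cite{IMP}, who obtained an $\mathcal O(\log^2n+m\log n)$-approximation for unit weights. They also obtained a constant ratio for large $m$ when the policy may use $(1+\varepsilon)m$ machines. Without extra machines, ratios sublinear in $m$ were found for Bernoulli jobs, whose processing time is either $0$ or one job-specific value. For such jobs with unit weights, Gupta, Moseley and Zhou \cite{GMZ} gave an $\widetilde{\mathcal O}(\sqrt m)$-approximation. Antoniadis, Hoeksma, Schewior and Uetz \cite{AHSU} gave an $\mathcal O(\log n)$-approximation in quasi-polynomial time, and a PTAS when the number of distinct values is constant.

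Our starting point is the work of B\'erczi, Kir\'aly and Omlor \cite{BKO} on the deterministic problem $1|rm=1,p_j=0|\sum w_jC_j$. They approximate the weight that is \emph{left over} at each time. In their $(4+\varepsilon)$-approximation, each power of two has its own covering problem, whose solution is a set of jobs to postpone, and a job is assigned to the latest time that asks for it. Their PTAS replaces single time points by overlapping windows. Postponed sets are also the basis of the universal sequences of Epstein et al.\ \cite{Epstein}. This viewpoint suits our problem because a union of postponed sets loses only in weight and never in capacity. A loss in capacity would be fatal, as the optimum can change by an exponential factor when the number of machines is halved \cite{GMZ}.

\paragraph{Our results}
We first index the postponed sets by a time scale and a failure probability. This gives a short proof of the bound of \cite{IMP} and extends it to arbitrary weights.

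\begin{restatable}{theorem}{thmfew}
\label{thm:few}
One can compute in polynomial time an ordering of the jobs for which list scheduling is an $\mathcal O((m+\log n)\log n)$-approximation for $\prob$.
\end{restatable}

The main work concerns large $m$. We prove that when most machines are blocked by jobs that were unlikely to be long, the fluctuation in their number is essentially one Poisson variable, under every policy. For each window of time scales and each value of this variable we prepare a plan by linear programming. Our policy keeps a small fraction of the machines in reserve until it has observed the fluctuation, and only then selects a plan.

\begin{restatable}{theorem}{thmmany}
\label{thm:many}
There is a constant $c$ such that $\prob$ with $m\ge c\log^7n$ has a deterministic polynomial-time $\mathcal O(\log^7n)$-approximation.
\end{restatable}

Together these give the main result.

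\begin{restatable}{theorem}{thmmain}
\label{thm:main}
There is a deterministic polynomial-time $\mathcal O(\log^8n)$-approximation for $\prob$.
\end{restatable}

All hidden constants are absolute. We have not optimized the exponent, and we do not decide whether a constant ratio is possible.

\paragraph{Organization}
Section~\ref{sec:prelim} describes the model and the tools used in both algorithms. Section~\ref{sec:few} proves Theorem~\ref{thm:few}. Section~\ref{sec:many} treats the fluctuation, the plans and the adaptive policy, and proves Theorems~\ref{thm:many} and~\ref{thm:main}.

\section{Preliminaries}
\label{sec:prelim}

There are $m$ identical machines and a set $J$ of $n$ \textbf{jobs}. Job $j$ has a weight $w_j\ge0$ and a random processing time $p_j\ge0$ with mean $\mu_j$. The $p_j$ are independent, and each distribution is given as a finite list of rational values and probabilities. A job can be started only on a free machine, which it then occupies from $S_j$ until $C_j=S_j+p_j$. A \textbf{policy} starts jobs using only what has happened so far, and it may leave machines idle. It runs in polynomial time if all its decisions can be computed in time polynomial in the input length. We fix an optimal policy, with starting times $S^*_j$, completion times $C_j^*$ and expected cost $\opv$.

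We assume $2\le m<n$, since the other cases can be solved exactly. Jobs with $\mu_j=0$ are run first and then ignored, and time is scaled so that $\mu_j\ge1$ for the others. Hence $w(J)\le\sum_jw_j\mu_j\le\opv$, and it suffices to bound $\E\sum_jw_jS_j$. Throughout, $\lambda=\lceil120\ln n\rceil$.

A \textbf{scale} is an integer $s\ge0$. Job $j$ is \textbf{$s$-long} if $p_j>2^s$, and \textbf{$s$-short} otherwise. For $X\subseteq J$, let $\hQ_s(X)$ be the number of $s$-long jobs in $X$, and let $\hV_s(X)$ be the total processing time of the $s$-short jobs in $X$ divided by $2^s$. Put
\[
q_{sj}=\E\,\hQ_s(\{j\}),\quad v_{sj}=\E\,\hV_s(\{j\}),\quad
Q_s(X)=\sum_{j\in X}q_{sj},\quad V_s(X)=\sum_{j\in X}v_{sj}.
\]
We use the last two sums also when $X$ is random.

Let $I_s=\{j:S_j^*\le2^s\}$. In every outcome,
\begin{equation}\label{eq:opt}
\hQ_s(I_s)\le m,\qquad \hV_s(I_s)\le2m,\qquad
\hQ_s(I_{s-1})+\tfrac12\hV_s(I_s\setminus I_{s-1})\le m\quad(s\ge1).
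\end{equation}
Indeed, the $s$-long jobs of $I_s$ are all running at time $2^s$, and its $s$-short jobs finish by time $2^{s+1}$. The $s$-long jobs of $I_{s-1}$ hold their machines throughout $(2^{s-1},2^s]$, so the jobs of $I_s\setminus I_{s-1}$ run on the other machines.

If $X$ is a fixed set of jobs with $\mu_j\le y$ for all $j\in X$, then independence and Markov's inequality give
\begin{equation}\label{eq:tail}
\Pr[\text{at least $k$ jobs of $X$ have $p_j>t$}]\le(ny/t)^k.
\end{equation}

We generate the processing times from independent exponential variables $\xi_j$ of mean $1$, by letting $p_j>t$ if and only if $\xi_j<-\ln\Pr[p_j\le t]$. Thus $j$ is $s$-long exactly when $\xi_j<h_{sj}$, where $h_{sj}=-\ln(1-q_{sj})\in[0,\infty]$. We write $h_s(X)=\sum_{j\in X}h_{sj}$.

The \textbf{start order} $j_1,\dots,j_n$ of a policy lists the jobs in the order in which it starts them. The job $j_k$ is determined by $\xi_{j_1},\dots,\xi_{j_{k-1}}$, and conditionally on these values $\xi_{j_k}$ is still exponential with mean $1$. An \textbf{interval} is a set of consecutive jobs in the start order. It is \textbf{initial} if it begins with $j_1$. The next two claims are standard.

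\begin{claim}\label{cl:conc}
Fix a policy, a number $A\ge4\lambda$, and functions $f_j$ with values in $[0,1]$. Let $\hF(X)=\sum_{j\in X}f_j(\xi_j)$ and $F(X)=\sum_{j\in X}\E f_j(\xi_j)$. With probability at least $1-2n^2e^{-\lambda}$, every interval $X$ with $\min\{F(X),\hF(X)\}\le A$ satisfies $|\hF(X)-F(X)|\le4\sqrt{\lambda A}$.
\end{claim}
\begin{proof}
Let $\alpha=\sqrt{\lambda/A}\le1/2$. Since $e^x\le1+x+x^2$ for $|x|\le1$, a random variable $Y\in[0,1]$ satisfies $\E e^{\pm\alpha(Y-\E Y)}\le e^{\alpha^2\E Y}$. Let $X$ be the interval between two fixed positions. Revealing the jobs in the start order shows that $\exp(\pm\alpha(\hF(X)-F(X))-\alpha^2F(X))$ has expectation at most $1$. By Markov's inequality and a union bound, with the stated probability every interval satisfies $d:=|\hF(X)-F(X)|\le\alpha F(X)+\lambda/\alpha$. If $\min\{F(X),\hF(X)\}\le A$, then $F(X)\le A+d$, so $d\le2\sqrt{\lambda A}+d/2$.
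\end{proof}

\begin{claim}\label{cl:clock}
Fix a policy, a scale $s$ and a set $J'\subseteq J$. Lay segments of length $\min\{\xi_j,h_{sj}\}$, for $j\in J'$, end to end on the half-line in the start order. Mark the right end of the segment of each $s$-long job, and continue after the last segment with an independent Poisson process of rate $1$. Then the marks form a Poisson process of rate $1$.
\end{claim}
\begin{proof}
Given all jobs started before $j$, the segment of $j$ is distributed as a fresh Poisson process stopped at its first point or at time $h_{sj}$, whichever is earlier. The claim follows from the strong Markov property.
\end{proof}

We combine postponed sets by the rule of \cite[Section 4.2]{BKO}. Suppose that we have a family of job sets $U$, each with a positive \textbf{price}. The \textbf{priority} $\rho_j$ of job $j$ is the maximum of $\mu_j$ and the prices of the sets containing $j$. The \textbf{list} orders the jobs by nondecreasing $\rho_j$. Let $W(y)=w(\{j:\rho_j\ge y\})$. Then for every $y>0$,
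\begin{equation}\label{eq:union}
\sum_jw_j\rho_j\le\opv+\sum_U{\rm price}(U)\,w(U),\qquad
\sum_{s\ge0}y2^s\,W(y2^s)\le2\sum_jw_j\rho_j.
\end{equation}
The second inequality is a geometric sum for each job. Our prices will be products of a time and a probability.

\section{The problem \texorpdfstring{$\prob$}{P||E sum wjCj} with few machines}
\label{sec:few}

List scheduling starts the next job of the list whenever a machine is free. As in \cite{IMP,GMZ}, we distinguish two reasons for a job to be late: its predecessors contain too much short work, or they contain $m$ long jobs.

\thmfew*
\begin{proof}
Let $A=4(m+\lambda)$. Let $\Gamma$ denote the $m$th point of a Poisson process of rate $1$, and define $\gamma_r$ by $\Pr[\Gamma\le\gamma_r]=2^{-r}$. For each scale $s$ we compute
\begin{itemize}
\item a set $U_s$ with $V_s(J\setminus U_s)\le3A$, of price $2^s$;
\item for $r=1,\dots,\lambda$, a set $U_{sr}$ with $h_s(J\setminus U_{sr})\le\gamma_r$, of price $2^{s-r}$.
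\end{itemize}
These are minimum knapsack problems, so we can take each set to have at most twice the minimum weight \cite{KPP}. Once $2^s$ exceeds $n$ times the largest possible processing time, all the sets are taken to be empty. Thus only polynomially many scales matter. We use the list of this family.

\begin{claim}\label{cl:few}
$\sum_jw_j\rho_j\le17\,\opv$.
\end{claim}
\begin{proof}
Let $Y_s=\{j:C^*_j>2^s\}$. By \eqref{eq:opt} and Claim~\ref{cl:conc}, we have $V_s(I_s)\le3A$ with probability at least $1/2$. In that case $J\setminus I_s\subseteq Y_s$ is a candidate for $U_s$. Hence $w(U_s)\le4\,\E w(Y_s)$.

Apply Claim~\ref{cl:clock} to the optimal policy with $J'=J$, and let $\Gamma$ be the $m$th mark. A job outside $Y_s$ is $s$-short, so its segment has length $h_{sj}$. It is preceded by fewer than $m$ jobs that are $s$-long, because $m$ such jobs hold all machines until after time $2^s$. Therefore $h_s(J\setminus Y_s)\le\Gamma$. So $Y_s$ is a candidate for $U_{sr}$ on the event $\gamma_{r+1}<\Gamma\le\gamma_r$, which has probability $2^{-r-1}$. These events are disjoint, and we get $\sum_r2^{-r}w(U_{sr})\le4\,\E w(Y_s)$.

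Since $\sum_s2^s\,\E w(Y_s)\le2\,\opv$, the claim follows from \eqref{eq:union}.
\end{proof}

Fix a job $j$ and let $P$ be the set of its predecessors in the list. All machines run jobs of $P$ until time $S_j$.

Suppose that $2\rho_j<2^s\le n^4\rho_j$, and choose $r$ with $2^{s-r-1}\le\rho_j<2^{s-r}$. Then $1\le r\le\lambda$, and $P$ is disjoint from $U_s$ and $U_{sr}$. Claim~\ref{cl:clock} gives
\[
\Pr[\hQ_s(P)\ge m]\le\Pr[\Gamma\le h_s(P)]\le2^{-r}\le2\rho_j2^{-s}.
\]
Claim~\ref{cl:conc}, with $3A$ in place of $A$, gives $\Pr[\hV_s(P)>7A]\le n^{-4}\le\rho_j2^{-s}$. If neither event occurs, then some $s$-short job of $P$ is running at every time before $S_j$, so $S_j\le7A\cdot2^s$. Thus $\Pr[S_j>7A\cdot2^s]\le3\rho_j2^{-s}$.

For $2^s>n^4\rho_j$ we use $m\ge2$. If $S_j>2^s$, then two jobs of $P$ are longer than $2^s/n$. By \eqref{eq:tail}, this has probability at most $(n^2\rho_j2^{-s})^2$. Altogether,
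\[
\E S_j\le7A\Bigl(1+\sum_{s\ge0}2^s\Pr[S_j>7A\cdot2^s]\Bigr)=\mathcal O(A\rho_j\log n),
\]
and the ratio follows from Claim~\ref{cl:few}.

To work with rational numbers, round each finite $h_{sj}$ up by a factor of at most $1+1/m$, and round $\gamma_r$ up by a factor between $1+1/m$ and $(1+1/m)^2$. Every candidate remains a candidate. The density of $\Gamma$ is proportional to $x^{m-1}e^{-x}$, so $\Pr[\Gamma\le ax]\le a^m\Pr[\Gamma\le x]$ for $a\ge1$. Hence the bound $2^{-r}$ above grows by a factor of at most $e^2$.
\end{proof}

\section{The problem \texorpdfstring{$\prob$}{P||E sum wjCj} with many machines}
\label{sec:many}

The factor $m$ in Theorem~\ref{thm:few} arises because the proof relies on just one machine for the short work. To avoid it, we will run some light jobs ahead of their turn, before heavier jobs block most machines. Whether there is room for them depends on how many of the heavier jobs turn out to be long.

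We assume that $m\ge c_0\lambda^7$ for a sufficiently large constant $c_0$. In particular, $n$ and $\lambda$ are large. Set
\[
L=\lceil\log_2n\rceil,\quad
\Delta=\bigl\lceil\sqrt{m/\lambda}\,\bigr\rceil,\quad
u=\frac{m}{32\lambda^2},\quad
b=\Bigl\lfloor\frac u{8L}\Bigr\rfloor,\quad
K=\frac{8m}b.
\]
Here $L$ bounds the length of a window, $\Delta$ is the precision with which we count blocked machines, and $b$ is the size of the reserve. By the assumption on $m$,
\begin{equation}\label{eq:par}
4L\le4\lambda\le\Delta,\quad10\lambda\Delta\le b,\quad8bL\le u,\quad
2\lambda\Delta\le m^{2/3},\quad4\lambda\le K=\mathcal O(\lambda^3).
\end{equation}
We use these inequalities without further reference. Let $B_s=\{j:\lambda\mu_j>2^s\}$. These jobs are cheap to postpone, since
\begin{equation}\label{eq:big}
\sum_s2^sw(B_s)\le2\lambda\sum_jw_j\mu_j\le2\lambda\,\opv.
\end{equation}
Every job outside $B_s$ has $q_{sj}\le1/\lambda$.

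\subsection{Fluctuation of the number of blocked machines}

\begin{claim}\label{cl:typical}
For every policy and scale $s$ there is a Poisson variable $N_s$ of mean $m$ such that the following statements hold simultaneously with probability at least $1-e^{-3\lambda/4}$. Let $X$ be any interval, let $s\le i\le s+L$, let $\hF$ be any of
\[
\hQ_i(X),\quad\hQ_i(X\cap B_s),\quad\hQ_i(X\setminus B_s),\quad\hQ_s(X)-\hQ_i(X),\quad\hV_i(X),
\]
and let $F$ be the same expression without hats.
\begin{itemize}
\item[\rm(T1)] If $\min\{F,\hF\}\le2u$, then $|\hF-F|\le\Delta$.
\item[\rm(T2)] If $\min\{F,\hF\}\le4m$, then $|\hF-F|\le8\lambda\Delta$.
\item[\rm(T3)] If $X$ is initial and $m-4b\le\hQ_s(X\setminus B_s)\le m$, then
\[
\bigl|\hQ_s(X\setminus B_s)-Q_s(X\setminus B_s)-(N_s-m)\bigr|\le17\Delta.
\]
\end{itemize}
\end{claim}
\begin{proof}
Statements (T1) and (T2) follow from $\mathcal O(L)$ applications of Claim~\ref{cl:conc}, with $A=2u$ and $A=4m$.

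Apply Claim~\ref{cl:clock} with $J'=J\setminus B_s$. Let $\Pi(y)$ be the number of marks in $[0,y]$, and put $N_s=\Pi(m)$. For $\alpha=\sqrt{\lambda/u}$, the processes $\exp(\pm\alpha(\Pi(y)-y)-\alpha^2y)$ are supermartingales. The same is true for the Poisson processes seen from $m$ to the right and to the left. By the maximal inequality, with probability at least $1-4e^{-\lambda}$,
\begin{equation}\label{eq:flat}
|\Pi(y)-y-(N_s-m)|\le2\sqrt{\lambda u}\le\Delta\qquad\text{whenever }|y-m|\le u.
\end{equation}

For $j\notin B_s$, the segment length $\ell_j=\min\{\xi_j,h_{sj}\}$ has mean $q_{sj}$, and $h_{sj}\le2/\lambda$. Thus $f_j=\frac\lambda2(h_{sj}-\ell_j)$ lies in $[0,1]$, and it vanishes unless $j$ is $s$-long. Put $f_j=0$ for $j\in B_s$, and apply Claim~\ref{cl:conc} once more with $A=4m$.

Now let $X$ be as in (T3), and let $y=\sum_{j\in X\setminus B_s}\ell_j$. Since $\sum_{j\in X}f_j\le m$, we get
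\[
|y-Q_s(X\setminus B_s)|\le\tfrac2\lambda\cdot8\lambda\Delta=16\Delta.
\]
Together with (T2) this gives $|y-m|\le4b+8\lambda\Delta+16\Delta\le u$. As $\Pi(y)=\hQ_s(X\setminus B_s)$, statement (T3) follows from \eqref{eq:flat}. The total failure probability is $\mathcal O(Ln^2e^{-\lambda})\le e^{-3\lambda/4}$.
\end{proof}

An outcome satisfying (T1)--(T3) is \textbf{$s$-typical} for the policy. For each integer $r$ with $|r|\le\lambda$, fix a rational $\pi_r$ with $\pi_r\le\exp(-r^2/(2\lambda))\le2\pi_r$, taking $\pi_0=1$. By Stirling's formula, $\Pr[N_s=m+y]=\Theta(m^{-1/2}\exp(-y^2/(2m)))$ for integers $|y|\le m^{2/3}$. If $y=(r+\mathcal O(1))\Delta$, then $y^2/(2m)=r^2/(2\lambda)+\mathcal O(1)$. Hence, for integers $|r|\le\lambda$ and $|a|\le23$,
\begin{equation}\label{eq:local}
\Pr\bigl[\lfloor(N_s-m)/\Delta\rfloor=r+a\bigr]=\Theta\bigl(\pi_r/\sqrt\lambda\bigr).
\end{equation}
So giving up $\mathcal O(\Delta)$ machines changes the relevant probabilities only by a constant factor. This is what replaces the use of extra machines.

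\subsection{Plans for a window of scales}

Let $s$ be a scale and let $|r|\le\lambda$. An \textbf{$(s,r)$-plan} consists of an \textbf{end} $z$ with $s<z\le s+L$ and a partition $J=X_s\cup\dots\cup X_z$ into possibly empty sets. Writing $X_{\le i}=X_s\cup\dots\cup X_i$, and similarly $X_{<i}$ and $X_{\ge i}$, we require
\begin{align}
Q_i(X_{\le i})&\le m-r\Delta&&(s\le i<z),\tag{P1}\\
Q_i(X_{<i})+\tfrac12V_i(X_i)&\le m-r\Delta&&(s<i<z),\tag{P2}\\
V_s(X_s)&\le3m,\tag{P3}\\
Q_z(X_{<z})&\le m-3b,\tag{P4}\\
Q_s(X_s)-Q_{z-1}(X_s)&\le u,\tag{P5}\\
Q_i(X_{\le i}\setminus X_s)&\le u&&(s<i<z).\tag{P6}
\end{align}
The \textbf{cost} of the plan is $\sum_{i=s+1}^z2^iw(X_i)$.

The jobs of $X_i$ are meant to start around time $2^i$, and $X_z$ is left for later windows. Conditions (P1) and (P2) are capacity constraints in the style of the time-indexed relaxation of \cite{SSU}, for the case that $r\Delta$ more machines are blocked than expected. Condition (P4) restores the reserve at the end. Conditions (P5) and (P6) ensure that little new randomness arises inside the window.

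\begin{claim}\label{cl:lp}
In polynomial time we can find an end and a partition that satisfy {\rm(P1)--(P6)} with every right-hand side increased by $\Delta$, and whose cost is at most that of any $(s,r)$-plan.
\end{claim}
\begin{proof}
A plan exists: take $z=s+1$ and $X_s=\emptyset$. For each $z$, consider the linear program that assigns each job fractionally to the indices $s,\dots,z$, subject to (P1)--(P6). Take a basic optimal solution for the best $z$. Apart from the assignment equations and nonnegativity there are at most $4L$ constraints, and their coefficients lie in $[0,1]$. By the usual count of nonzero variables (as in \cite{LST}), at most $4L$ jobs are split. Assign each split job to the smallest index in its support. The cost does not increase, and each left-hand side grows by at most $4L\le\Delta$.
\end{proof}

We call this the \textbf{computed $(s,r)$-plan}, and denote its cost by $\cost(s,r)$ and its end by $z(s,r)$. Once $2^s$ exceeds $\lambda n$ times the largest possible processing time, $B_s$ is empty, and we take $X_s=J$ and $z=s+1$. So only polynomially many linear programs are needed.

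The next claim is our lower bound on the adaptive optimum.

\begin{claim}\label{cl:lower}
$\sum_{s}\sum_{|r|\le\lambda}\pi_r\,\cost(s,r)=\mathcal O(\lambda^{3/2})\,\opv$.
\end{claim}
\begin{proof}
Fix $s$, apply Claim~\ref{cl:typical} to the optimal policy, and define
\[
\Lambda_s=2^{s+1}w(B_s)+\sum_{j:\,S_j^*>2^s}w_j\min\{2S_j^*,2^{s+L}\}.
\]
We show that every $s$-typical outcome with $N_s-m\ge(r+21)\Delta$ yields an $(s,r)$-plan of cost at most $\Lambda_s$. In such an outcome $V_s(I_s)\le3m$, by \eqref{eq:opt} and (T2). This gives (P3) in both cases below.

\smallskip\noindent\emph{Case 1: $\hQ_s(I_s\setminus B_s)\le m-4b$.}
Take $z=s+1$ and $X_s=I_s\setminus B_s$. By (T2), $Q_s(X_s)\le m-3b$, which implies (P1) and (P4). The remaining conditions are trivial, and the cost is at most $\Lambda_s$.

\smallskip\noindent\emph{Case 2: $\hQ_s(I_s\setminus B_s)>m-4b$.}
By \eqref{eq:opt}, $\hQ_s(I_s\cap B_s)<4b$. Let $z>s$ be the least index with $\hQ_z(I_{z-1})\le m-4b$. Put $X_s=I_s$, $X_i=I_i\setminus I_{i-1}$ for $s<i<z$, and $X_z=J\setminus I_{z-1}$.

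For $s<i<z$, the choice of $z$ and \eqref{eq:opt} give $\hQ_i(X_i)<4b$ and $\hV_i(X_i)<8b$. The number of long jobs in a set does not increase with the scale. Summing over the sets $X_{s+1},X_{s+2},\dots$, we obtain for $s<i<z$
\begin{equation}\label{eq:turn}
\hQ_i(I_i\setminus I_s)\le4b(i-s),\qquad
\hQ_i(I_s)=\hQ_i(I_{i-1})-\hQ_i(I_{i-1}\setminus I_s)\ge m-4b(i-s).
\end{equation}

Markov's inequality gives $Q_{s+L}(J\setminus B_s)\le n2^{-L}\le1$. By (T1), it follows that $\hQ_{s+L}(I_s)\le4b+1+\Delta<m-4bL$. Comparing with \eqref{eq:turn}, we see that $z\le s+L$. A job in $X_i$ with $i>s$ has $S_j^*>2^{i-1}$, so the cost is at most $\Lambda_s$.

Condition (P4) follows from (T2). By \eqref{eq:opt} and \eqref{eq:turn}, the left-hand sides of (P5) and (P6), taken with hats, are at most $4bL\le u/2$. So these two conditions follow from (T1).

It remains to check (P1) and (P2). Let $Z=\hQ_s(I_s\setminus B_s)-Q_s(I_s\setminus B_s)$. By (T3), $Z\ge(r+4)\Delta$. For $s\le i<z$ and an initial interval $X$ with $I_s\subseteq X\subseteq I_i$, write
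\[
\hQ_i(X)=\hQ_s(I_s\setminus B_s)+\hQ_s(I_s\cap B_s)-\bigl(\hQ_s(I_s)-\hQ_i(I_s)\bigr)+\hQ_i(X\setminus I_s).
\]
The same identity holds without hats. Each of the last three quantities is at most $u$, so (T1) gives
\[
Q_i(X)\le\hQ_i(X)-Z+3\Delta\le\hQ_i(X)-(r+1)\Delta.
\]
Also by (T1), $V_i(X_i)\le\hV_i(X_i)+\Delta$ for $s<i<z$. Taking $X=I_i$ and $X=I_{i-1}$ and using \eqref{eq:opt}, we get (P1) and (P2). This finishes Case~2.

\smallskip
The events $\lfloor(N_s-m)/\Delta\rfloor=r+21$ are disjoint. By \eqref{eq:local}, each has probability $\Omega(\pi_r/\sqrt\lambda)$. This remains true after removing the atypical outcomes, because $\pi_r\ge\frac12e^{-\lambda/2}$. Hence $\sum_r\pi_r\,\cost(s,r)=\mathcal O(\sqrt\lambda)\,\E\Lambda_s$.

Finally, we sum over the overlapping windows. For a job $j$, each of the $L$ largest scales with $2^s<S_j^*$ contributes at most $2w_jS_j^*$ to the second term of $\Lambda_s$. The smaller scales contribute at most $2w_jS_j^*$ in total. With \eqref{eq:big} we get $\sum_s\E\Lambda_s=\mathcal O(\lambda)\,\opv$.
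\end{proof}

\subsection{An \texorpdfstring{$\mathcal O(\log^7n)$}{O(log7 n)}-approximation for large \texorpdfstring{$m$}{m}}

We define priorities and the list from the following postponed sets. Each $B_s$ has price $2^s$. For each computed $(s,r)$-plan, the set $J\setminus X_s$ has price $\pi_r2^s$, and the set $X_z$ has price $\pi_r2^z$. By \eqref{eq:union}, \eqref{eq:big} and Claim~\ref{cl:lower},
\begin{equation}\label{eq:rho}
\sum_jw_j\rho_j=\mathcal O(\lambda^{3/2})\,\opv.
\end{equation}

The policy runs in stages, beginning with stage $0$, until all jobs have been started. A job is \textbf{known to be $s$-long} once it has been processed for $2^s$ time units without finishing. It stays so after its completion.

\begin{algorithm}[h!]
\caption{Stage $s$ of the policy for $\prob$.}\label{alg:stage}
\begin{enumerate}
\item Take the unstarted jobs with $\rho_j<2^s$ in list order. Start the next one whenever the number of running jobs plus the number of completed $s$-long jobs is less than $m-b$. Stop when no such job is left, or when at least $m-2b$ jobs are known to be $s$-long. Then pause for $2^s$ time units.
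\item If all jobs with $\rho_j<2^s$ have been started, go to stage $s+1$. Otherwise let $P$ be the set of all jobs started so far, and set
\[
Z=\hQ_s(P)-Q_s(P),\qquad r=\lceil Z/\Delta\rceil+5.
\]
If $|r|>\lambda$, go to stage $s+1$. Otherwise let $X_s,\dots,X_z$ be the computed $(s,r)$-plan. If $P\not\subseteq X_s$, go to stage $s+1$.
\item Perform rounds $i=s,\dots,z-1$. In round $i$, take the unstarted jobs of $X_i$ with $\rho_j<\pi_r2^z$, those with $v_{ij}\ge Kq_{ij}$ first. Start the next one whenever a machine is free. The round ends when they have all been started. After the last round, go to stage $z$.
\end{enumerate}
\end{algorithm}

\thmmany*
\begin{proof}
We analyze Algorithm~\ref{alg:stage}. After the pause, the value $\hQ_s(P)$ has been observed, so this is a valid policy. Once $2^s$ exceeds all priorities and all possible processing times, Step~1 starts every remaining job. The running time is therefore polynomial.

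Outside Step~3, \emph{the started jobs form a prefix of the list}. Indeed, every job of $X_z$ has $\rho_j\ge\pi_r2^z$. So the set of started jobs after Step~3 is $P\cup\{j:\rho_j<\pi_r2^z\}$, a union of two prefixes.

From now on, Claim~\ref{cl:typical} is applied to our own policy. An executed stage $s$ is \textbf{good} if the outcome is $s$-typical and Step~2 does not compute a value $r$ with $|r|>\lambda$. Otherwise it is \textbf{bad}.

\begin{claim}\label{cl:r}
If Step~2 of stage $s$ computes a value $r$ in an $s$-typical outcome, then $m-2b\le\hQ_s(P)\le m-b$. For $|r|\le\lambda$, stage $s$ is good and computes $r$ with probability $\mathcal O(\pi_r/\sqrt\lambda)$. It is bad with probability at most $n^{-20}$.
\end{claim}
\begin{proof}
The lower bound on $\hQ_s(P)$ is the stopping condition of Step~1. For the upper bound, consider the job of $P$ that was started last. If it was started in Step~1 of a stage $s'\le s$, then $\hQ_s(P)\le\hQ_{s'}(P)\le m-b$. If it was started in Step~3, then $P\subseteq X_{<z}$ for a computed plan with end $z\le s$. In that case $Q_s(P)\le m-3b+\Delta$ by (P4), and the bound follows from (T2).

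The prefix $P$ misses a job of priority less than $2^s$, so $P\cap B_s=\emptyset$. By (T3), $|Z-(N_s-m)|\le17\Delta$, and hence $|N_s-m-r\Delta|\le23\Delta$. The second statement now follows from \eqref{eq:local}. If $|r|>\lambda$, then $|N_s-m|\ge(\lambda-23)\Delta$. By the Chernoff bound, the stage is bad with probability at most
\[
e^{-3\lambda/4}+2e^{-(\lambda-23)^2/(4\lambda)}\le e^{-\lambda/6}\le n^{-20}.\qedhere
\]
\end{proof}

Let $T=(2K+1)(\log_2m+1)=\mathcal O(\lambda^4)$.

\begin{claim}\label{cl:time}
In a good stage $s$, Step~1 takes time at most $T2^s$, and round $i$ of Step~3 takes time at most $T2^i$.
\end{claim}
\begin{proof}
Before the pause in Step~1, more than $b$ running jobs are not known to be $s$-long. A job spends at most $\min\{p_j,2^s\}$ time in this state. At most $m$ jobs are running when the stage begins, and at most $m$ of the jobs started in the step are $s$-long. Since $\pi_0=1$, the jobs started in the step lie in the first set of the computed $(s,0)$-plan. By (P3) and (T2), the $s$-short ones among them have total length at most $4m2^s$. So the step takes time at most $(6m/b+1)2^s\le T2^s$.

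Now suppose that Step~3 is executed, and put $\kappa=m-Z-4\Delta$. Since $m-r\Delta+\Delta\le\kappa$, the computed plan satisfies (P1) and (P2) with right-hand side $\kappa$. By Claim~\ref{cl:r},
\begin{equation}\label{eq:reserve}
b/2\le\kappa-Q_s(P)=m-\hQ_s(P)-4\Delta\le2b.
\end{equation}
Fix a round $i$. Let $R$ be the set of its jobs, and let $P'$ be the set of jobs started before it. Consider any moment of the round. Let $X$ be the set of jobs started so far, and let $R'=R\setminus X$. Then $P\subseteq X\subseteq X_{\le i}$, and $P$, $X\setminus P$ and $R'$ are intervals.

We first bound the number of blocked machines. By (P5), $Q_s(P)-Q_i(P)\le u+\Delta\le2u$. By (P1), \eqref{eq:reserve} and (P6),
\[
Q_i(X\setminus P)\le Q_s(X_s\setminus P)+Q_i(X_{\le i}\setminus X_s)\le2b+u+\Delta\le2u.
\]
Apply (T1) to the last two terms of $\hQ_i(X)=\hQ_s(P)-(\hQ_s(P)-\hQ_i(P))+\hQ_i(X\setminus P)$. We obtain $\hQ_i(X)\le Q_i(X)+Z+2\Delta$. With (P1) this gives
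\begin{equation}\label{eq:free}
m-\hQ_i(X)\ge\kappa-Q_i(X)+2\Delta>0.
\end{equation}

Next we bound the remaining short work. Let $\beta=\kappa-Q_i(P')$. We have $Q_i(R)\le\beta$ by (P1). We also have $V_i(R)\le\min\{K\beta,4m\}$, by (P2) if $i>s$, and by (P3) and \eqref{eq:reserve} if $i=s$. The jobs with $v_{ij}-Kq_{ij}\ge0$ are started first, so
\[
V_i(R')-KQ_i(R')\le\max\{0,\ V_i(R)-KQ_i(R)\}\le K(\beta-Q_i(R)).
\]
Equivalently, $V_i(R')\le K(\kappa-Q_i(X))$. By (T2), $\hV_i(R')\le V_i(R')+2K\Delta$. Together with \eqref{eq:free}, this yields
\begin{equation}\label{eq:work}
\hV_i(R')\le K\bigl(m-\hQ_i(X)\bigr).
\end{equation}

Let $f=m-\hQ_i(X)$ at the moment considered. After a further $2^i$ time units, the $i$-short jobs started up to that moment have finished. All machines are busy until the round ends. So from then on, as long as at most $m-f/2$ started jobs are $i$-long, at least $f/2$ machines run $i$-short jobs of $R'$. By \eqref{eq:work}, this can last for at most $2K2^i$ time units. Hence, within time $(2K+1)2^i$, either the round ends or the positive integer $m-\hQ_i(X)$ drops below half of its value. The latter can happen at most $\log_2m$ times.
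\end{proof}

The sum $\sum_jw_jS_j$ is the integral over time of the unstarted weight. Let $M_s$ be the unstarted weight at the beginning of stage $s$, and let $D_s$ be the duration of the stage. Both are $0$ if the stage is not executed. Let $s^+\le s+L$ denote the stage that follows $s$.

For a good stage $s$ that computes no value $r$, put $\Phi_s=2^sW(2^s)$. For a good stage that computes $r$, put
\[
\Phi_s=2^sW(\pi_r2^s)+2^{z}W(\pi_r2^{z})+\cost(s,r),\qquad\text{where }z=z(s,r).
\]
In all other cases, put $\Phi_s=0$.

A good stage satisfies $2^{s^+}M_{s^+}\le2\Phi_s$. This is clear if it computes no $r$, or if it executes Step~3. In the remaining case $P\not\subseteq X_s$, so the prefix $P$ contains a job of priority at least $\pi_r2^s$. Then every unstarted job has priority at least $\pi_r2^s$ as well.

During a round $i>s$, each unstarted job lies in $X_{\ge i}$ or has priority at least $\pi_r2^z$. By Claim~\ref{cl:time}, a good stage therefore contributes at most $2T(2^sM_s+\Phi_s)$ to the integral. A bad stage contributes at most $D_sM_s$, and it satisfies $2^{s^+}M_{s^+}\le2^{s+L}M_s$. Charging each term $2^sM_s$ to the preceding stage, we get
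\begin{equation}\label{eq:total}
\sum_jw_jS_j\le2Tw(J)+6T\sum_s\Phi_s+\sum_{s\text{ bad}}\bigl(D_s+2T2^{s+L}\bigr)M_s.
\end{equation}

For fixed $r$, each value of $z(s,r)$ arises from at most $L$ scales $s$. So Claim~\ref{cl:r} and \eqref{eq:union} give
\[
\E\sum_s\Phi_s\le2\sum_jw_j\rho_j+\mathcal O(\lambda^{-1/2})\sum_{|r|\le\lambda}\Bigl(2(L+1)\sum_jw_j\rho_j+\sum_s\pi_r\,\cost(s,r)\Bigr).
\]
By \eqref{eq:rho} and Claim~\ref{cl:lower}, this is $\mathcal O(\lambda^3)\,\opv$. It remains to deal with the bad stages.

\begin{claim}\label{cl:bad}
The last sum in \eqref{eq:total} has expectation $\mathcal O(\sum_jw_j\rho_j)$.
\end{claim}
\begin{proof}
Every job that runs during stage $s$ belongs to the fixed set $\{j:\rho_j<2^{s+L}\}$. Let $Y$ be the fourth largest processing time in this set, or $0$ if it has fewer than four jobs. Except during the pause, at least four jobs are running, so $D_s\le2^s+nY$. By \eqref{eq:tail}, $\Pr[Y>t]\le(n2^{s+L}/t)^4$, and thus $\E Y^2\le2(n2^{s+L})^2$. Since $2^L\le2n$ and $T=\mathcal O(n^2)$, it follows that
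\[
\E\bigl(D_s+2T2^{s+L}\bigr)^2=\mathcal O(n^64^s).
\]

Suppose that stage $s$ is executed, that $j$ is unstarted when it begins, and that $\rho_j<2^{s-L}$. The preceding stage has index at least $s-L$, and its Step~1 stopped before reaching $j$. So at least $m-2b\ge4$ predecessors of $j$ in the list are longer than $2^{s-L}$. By \eqref{eq:tail}, job $j$ is counted in $M_s$ with probability at most $(2n^2\rho_j2^{-s})^4$. This bound is trivially true when $\rho_j\ge2^{s-L}$.

By Claim~\ref{cl:r} and the Cauchy--Schwarz inequality, the expected contribution of $j$ is at most
\[
\mathcal O(n^3)\,w_j\sum_s2^s\min\bigl\{n^{-10},\,(2n^2\rho_j2^{-s})^2\bigr\}.
\]
Splitting the sum at $2^s=2n^7\rho_j$ gives two geometric series, each of value $\mathcal O(n^{-3}\rho_j)$.
\end{proof}

Substituting into \eqref{eq:total}, we conclude that $\E\sum_jw_jS_j=\mathcal O(T\lambda^3)\,\opv=\mathcal O(\log^7n)\,\opv$.
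\end{proof}

\subsection{An \texorpdfstring{$\mathcal O(\log^8n)$}{O(log8 n)}-approximation for arbitrary \texorpdfstring{$m$}{m}}

\thmmain*
\begin{proof}
If $m\ge c\log^7n$, use the policy of Theorem~\ref{thm:many}. Otherwise the list of Theorem~\ref{thm:few} has ratio $\mathcal O((m+\log n)\log n)=\mathcal O(\log^8n)$.
\end{proof}

\end{document}
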